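\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\M{{\cal M}}
\def\cL{{\cal L}}
\def\cR{{\cal R}}
\def\cF{{\cal F}}
\def\La{\check\Lambda_R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cs}{cs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}

\title{Coherent State Transforms and Schottky Bundles in Arbitrary Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Florentino, Mour\~ao and Nunes obtained the $SU(n)$ theta functions of an elliptic curve by asking for which distributions the norm density of the coherent state transform descends to the moduli space. We prove this characterization for every curve of genus $g\geq2$ and every compact, simple, simply connected group $K$. Solutions exist exactly at the times $1/(k+h)$, and they form a space of distributions on $K^g$ whose dimension is the Verlinde number. The main step is to show that every very stable bundle is a Schottky bundle, for any marking of the curve. This proves the conjecture that the Schottky map has dense image.
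\end{abstract}

\tableofcontents

\section{Introduction}

The coherent state transform (CST) of Hall \cite{Ha1} applies the heat operator to a function on a compact group $K$ and continues the result to the complexification $G=K_\C$. Florentino, Mour\~ao and Nunes used it to construct abelian theta functions \cite{FMN1}, and then non-abelian theta functions in genus one \cite{FMN2}.

Their main result concerns $K=SU(n)$, $n\geq3$. They ask for which times $t$ and which invariant distributions $\psi$ the norm density of the transform $C_t\psi$ descends to the moduli space of bundles through the Schottky map. This happens exactly for $t=1/(k+n)$. The transforms are then the level $k$ theta functions multiplied by a fixed denominator, and integration over a fundamental domain makes this identification unitary \cite[Section 5.2]{FMN2}.

For a marked curve $X$ of genus $g$, the Schottky map
$$S:G^g\dashrightarrow\M$$
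sends $\rho=(\rho_1,\dots,\rho_g)$ to the holomorphic bundle $E_\rho$ with holonomies $1$ along the $a$-cycles and $\rho_i$ along the $b$-cycles. For $g\geq2$ the obstacle to extending the theorem is our ignorance of the image of $S$. Its density is stated as a conjecture in \cite[Section 4.2]{FMN2}. The map is known to be a submersion at suitable unitary points \cite{Fl,CFF}, and Faltings proved a $p$-adic analogue of surjectivity for Mumford curves \cite{Fa1}. To our knowledge the complex conjecture has remained open.

In this paper we prove the conjecture and extend the characterization to all genera. There are four steps.

\begin{itemize}
\item[1)] The Chern--Simons functional of a handlebody trivializes the pull-back of the theta bundle $\cL$ to $G^g$. In this trivialization the hermitean structure becomes a weight $\nu$. In genus one $\nu$ is the Gaussian of \cite{FMN2}. We prove a quadratic lower bound for $-\log\nu$ (proposition \ref{lower}).

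\item[2)] This bound prevents the lift of a path from escaping to infinity. We deduce that \emph{every very stable $G$-bundle is of the form $E_\rho$}. So the image of $S$ contains a Zariski open dense set (theorem \ref{onto}).

\item[3)] On the maximal torus, the Jacobian of $S$ is built from the abelian CST of a reciprocal of Riemann's theta function. It follows that every divisor of $\M$ contains a point over which $S$ has a local section (proposition \ref{divisor}).

\item[4)] For $g\geq2$, let $F\neq0$ be holomorphic on $G^g$ and let $s$ be real. We prove that \emph{$|F|^2\nu^s$ descends to $\M$ if and only if $s$ is an integer $k\geq0$ and $F$ is the pull-back of a level $k$ theta function} (theorem \ref{descent}). No growth or regularity is assumed. The corresponding statement for Hall's transform on $K^g$, with the shift $k\to k+h$ by the dual Coxeter number, is our main result, theorem \ref{main}.
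\end{itemize}

Theorem \ref{main} contains the characterization in \cite{FMN2} as the case $g=1$, $K=SU(n)$, $n\geq3$. The extra solutions found there for $SU(2)$ do not occur when $g\geq2$. One feature of genus one is not extended: for $g\geq2$ we do not prove that the space of distributions is independent of the curve.

Other continuations of \cite{FMN2} include Tyurin's programme \cite{Ty} and the study of some parabolic bundles on the sphere in \cite{BFMN}. Andersen \cite{An} approaches the unitary structure in higher genus by different methods. Two of our tools come from elsewhere. The use of a flag in proposition \ref{lower} is the Iwasawa form of the $G/K$ action of Gaw\c edzki and Kupiainen \cite{GK}. The division by a theta function in lemma \ref{coset} is the device behind Bastiaans' dual window in Gabor analysis \cite{Ba}.

Section \ref{s2} sets up the CST on $K^g$. Section \ref{s3} carries out steps 1) and 2), section \ref{s4} step 3), and section \ref{s5} step 4).

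\section{The Coherent State Transform on $K^g$}\label{s2}

Let $K$ be compact, simple and simply connected. Let $\g$ be the Lie algebra of $G$, with Cartan subalgebra $\h$, maximal torus $T_\C$, coroot lattice $\La$ and dual Coxeter number $h$. Fix a faithful representation $G\subset SL(V)$ with $K\subset SU(V)$. We write $\tr$ for the multiple of the trace for which long roots have squared length 2, and $|x|^2=\tr(xx^*)$.

Let $X$ be a compact Riemann surface of genus $g\geq1$, with base point $x_0$, any canonical generators $a_i,b_i$ of $\pi_1(X,x_0)$, and period matrix $\Omega$. Choose pairwise disjoint annuli homotopic to the $a_i$, with moduli $m_i$ (height divided by circumference). Choose $\tau_i\in\C$ with $\Imm\tau_i=m_i$. For $g=1$ we take the largest annulus and $\tau_1=\Omega$. For $g\geq2$ we require
\begin{equation}\label{irr}
\Omega_{ii}\notin\Q+\Q\tau_i ,
\end{equation}
which excludes only countably many values of ${\rm Re}\,\tau_i$.

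Let $\delta$ be the Weyl vector and $c_\lambda=|\lambda+\delta|^2-|\delta|^2$. The transform $C^\tau_t$, $t>0$, multiplies the matrix coefficients of $K^g$ with highest weight $(\lambda_1,\dots,\lambda_g)$ by $\prod_ie^{\pi it\tau_ic_{\lambda_i}}$ and continues them to $G^g$. It maps distributions injectively to holomorphic functions \cite[Section 2.3]{FMN2}.

Write $\rho_i=x_ie^{2\pi Y_i}$ with $x_i\in K$ and $Y_i$ hermitean. Let $\alpha(Y_i)$ denote the value of a root on the dominant conjugate of $Y_i$. By \cite{Ha1,Ha2}, $C^\tau_t$ is unitary from $L^2(K^g)$ onto the holomorphic $L^2$ space of the measure
\begin{equation}\label{hall}
d\mu_t={\rm const}\cdot\prod_{i=1}^g e^{-2\pi|Y_i|^2/(tm_i)}\prod_{\alpha>0}\frac{\sinh2\pi\alpha(Y_i)}{2\pi\alpha(Y_i)}\;dx_i\,dY_i .
\end{equation}
The real parts of the $\tau_i$ only contribute a unitary operator that commutes with the Laplacian. By \cite{HL}, for every $n$ the integral $\int|C^\tau_tf|^2(1+|Y|)^{4n}d\mu_t$ is bounded by a constant times the square of a Sobolev norm of $f$.

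With $q_i=e^{2\pi i\tau_i}$, define the denominator
$$\Pi(\rho)=\prod_{i=1}^g\prod_{n\geq1}\det\nolimits_{\g}(1-q_i^n\Ad\rho_i).$$

\begin{lemma}\label{growth}
Let $k\geq0$ and let $F$ be holomorphic on $G^g$, with
\begin{equation}\label{gauss}
|F(\rho)|^2\leq C\exp\Big(2\pi k\sum_i|Y_i|^2/m_i\Big).
\end{equation}
Then $\Pi F=C^\tau_{1/(k+h)}\psi$ for a unique distribution $\psi$ on $K^g$.
\end{lemma}

\begin{proof}
The singular values of $\Ad\rho_i$ are $1$ and $e^{\pm2\pi\alpha(Y_i)}$. A matrix $B$ with singular values $s_j$ satisfies $|\det(1-B)|\leq\prod(1+s_j)$. For $a\geq0$,
$$\sum_{n\geq1}\log\big(1+e^{2\pi(a-nm)}\big)\leq\pi a^2/m-\pi a+C_m .$$
Since $\sum_{\alpha>0}\alpha(Y)^2=h|Y|^2$, we obtain
$$|\Pi|^2\leq C\prod_i\exp\Big(2\pi h|Y_i|^2/m_i-2\pi\sum_{\alpha>0}\alpha(Y_i)\Big).$$
Comparing with (\ref{hall}) for $t=1/(k+h)$ gives $|\Pi F|^2d\mu_t\leq C\,dx\,dY$. By Cauchy--Schwarz and the Sobolev bound,
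$$f\mapsto\int\Pi F\,\overline{C^\tau_tf}\,d\mu_t$$
is continuous on $C^\infty(K^g)$. It is therefore the hermitean pairing with a distribution $\psi$. Taking matrix coefficients for $f$ and using Schur orthogonality, we see that $C^\tau_t\psi$ and $\Pi F$ have the same Peter--Weyl expansion.
\end{proof}

\section{Schottky Bundles and the Chern--Simons Functional}\label{s3}

\subsection{Moduli Spaces}

We use the following standard facts.

\begin{itemize}
\item[(a)] The Picard group of the stack of $G$-bundles on $X$ is generated by a line bundle $\cL$. A power of $\cL$ descends to an ample bundle on the normal projective moduli space $\M$. The points of $\M$ are the polystable bundles, which are those carrying a flat $K$-connection. The level $k$ theta functions are the elements of $V_k=H^0(\cL^k)$, whose dimension is the Verlinde number. See \cite{Ku}.

\item[(b)] Semistable bundles with a frame at $x_0$ have no nontrivial automorphisms. They form a smooth connected variety $\cR$ of dimension $g\dim G$, with tangent spaces $H^1(X,\ad E(-x_0))$.

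\item[(c)] Let $g\geq2$. There are smooth Zariski open sets $\M'\subset\M$ and $\cR'\subset\cR$, with complements of codimension at least two, such that $\cR'\to\M'$ is a submersion, ${\rm Pic}\,\M'=\Z\cL$ and $H^0(\M',\cL^k)=V_k$.

Unless $g=2$ and $G=SL(2,\C)$, one takes the regularly stable bundles, that is, the stable ones with only central automorphisms \cite{Fa2,BH}. In the remaining case one takes $\M'=\M={\mathbb P}^3$ \cite{NR}. Near a general strictly semistable point the quotient map has the local model $(l,x,y)\mapsto(l,xy)$, which is a submersion outside codimension two.

\item[(d)] Let $g\geq2$. A bundle $E$ is \emph{very stable} if $H^0(X,\ad E\otimes K_X)$ has no nonzero element that is nilpotent at every point. Very stable bundles are stable and form a nonempty Zariski open set \cite{La,Fa2,Gi}.
\end{itemize}

Let $N$ be the handlebody in which the $a_i$ bound discs, oriented so that $\partial N=X$. Its fundamental group is free on the $b_i$. A point $\rho\in G^g$ is thus a flat bundle on $N$, framed at $x_0$, whose restriction to $X$ is $E_\rho$. Outside a proper analytic subset of $G^g$ the bundle $E_\rho$ is semistable, and we get points $\tilde S(\rho)\in\cR$ and $S(\rho)\in\M$. The differential of $\tilde S$ is the natural map
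\begin{equation}\label{dS}
H^1(N,x_0;\g_\rho)\longrightarrow H^1(X,\ad E_\rho(-x_0)).
\end{equation}
We call $\rho$ \emph{regular} if $E_\rho$ is semistable and (\ref{dS}) is invertible. The point $\rho=1$ is regular, because a holomorphic one-form with vanishing $a$-periods is zero.

\subsection{The Weight $\nu$}

A \emph{Schottky connection} is a flat connection $A$ on $N\times G$. Since $G$ is 2-connected, every flat connection on $X\times G$ with trivial holonomy along the $a_i$ extends to one. On $X$ write $A=A'+a$, of types $(1,0)$ and $(0,1)$. In a local coordinate $z=x+iy$ put
$$\Phi=A'+a^*=\phi\,dz,\qquad \|a\|^2=\int_X|a_{\bar z}|^2dx\,dy .$$
Thus $\Phi$ is the difference between $A$ and the unitary connection $a-a^*$. The hermitean part $P=\frac12(A+A^*)$ restricts on $X$ to $\frac12(\Phi+\Phi^*)$. With $\cs(A)=\tr(A\,dA+\frac23A^3)$, define
$$\Gamma(A)=\int_N\cs(A)-\int_X\tr(A'\wedge a),\qquad
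I(A)=\int_X|\phi|^2dx\,dy+\frac{4i}3\int_N\tr P^3 .$$

\begin{lemma}\label{cs}
Along a family of Schottky connections,
\begin{equation}\label{var}
\dot\Gamma=2\int_X\tr(\dot a\wedge A').
\end{equation}
Any flat matrix-valued connection satisfies
\begin{equation}\label{imcs}
\Imm\cs(A)=\frac{4i}3\tr P^3+\frac i2\,d\tr(A\wedge A^*).
\end{equation}
For a Schottky connection, $I(A)=\Imm\Gamma(A)+2\|a\|^2$.
\end{lemma}

\begin{proof}
The variation of $\cs(A)$ is $2\tr(\dot A\wedge F_A)+d\tr(\dot A\wedge A)$. This gives (\ref{var}). Put $B=A-P$ and integrate the same formula along the segment from $B$ to $A$:
$$\cs(A)=\cs(B)+2\tr(PF_B)+\tr(P\,d_BP)+\tfrac23\tr P^3+d\tr(P\wedge B).$$
Flatness says that $F_B=-P^2$ and $d_BP=0$. The form $\cs(B)$ is real, while $\tr P^3$ and $\tr(P\wedge B)=-\frac12\tr(A\wedge A^*)$ are imaginary. This gives (\ref{imcs}). By Stokes' theorem, the integrand over $X$ in $\Imm\Gamma$ is then
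$$|A_z|^2-|a_{\bar z}|^2+2\,{\rm Re}\tr(A_za_{\bar z})=|\phi|^2-2|a_{\bar z}|^2 .\qedhere$$
\end{proof}

Changing the extension of $A$ to $N$ changes $\Gamma$ by an element of $8\pi^2\Z$. So $e^{i\Gamma/4\pi}$ and $I$ depend only on $A|_X$.

We recall the gauge-theoretic description of $\cL$ \cite{RSW,AdPW}. It is the quotient of the trivial line bundle over the space of forms $a$ by the complex gauge group. The group acts by the Wess--Zumino--Witten cocycle, which is the factor by which $e^{i\Gamma/4\pi}$ changes. A theta function $\theta\in V_k$ has pointwise norm $|\theta(a)|^2e^{-k\|a\|^2/\pi}$. On a polystable orbit this norm is largest where $a-a^*$ is flat, by the convexity of Donaldson's functional \cite{Do}. The maximum is a continuous function on $\M$, denoted by $|\theta|^2$.

It follows that $e^{i\Gamma/4\pi}$ is a holomorphic frame for the pull-back of $\cL$ to all of $G^g$. We write
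$$S^*\theta(\rho)=\theta(a)\,e^{-ik\Gamma(A)/4\pi},$$
where $A$ is any Schottky connection with holonomy $\rho$. This is an $\Ad$-invariant holomorphic function on $G^g$. The map $\theta\mapsto S^*\theta$ is injective, since $\rho=1$ is regular.

If $E_\rho$ is polystable, choose the gauge in which $a-a^*$ is flat and set
$$\nu(\rho)=e^{-I(A)/2\pi}.$$
By lemma \ref{cs},
\begin{equation}\label{norm}
|S^*\theta|^2\,\nu^k=|\theta|^2\circ S .
\end{equation}
For such $\rho$, and for $A$ in an arbitrary gauge, we also get
\begin{equation}\label{upper}
|S^*\theta(\rho)|^2\leq e^{kI(A)/2\pi}\max_\M|\theta|^2 .
\end{equation}
For $g=1$ and $\rho=e^{2\pi iv}$, $v\in\h$, the form $P$ is constant and
\begin{equation}\label{nu1}
\nu=\exp\big(-2\pi|\Imm v|^2/\Imm\tau\big).
\end{equation}
Thus $\nu^{1/t}$ is, up to a constant, the abelian heat kernel density of \cite{FMN2}.

\subsection{A Lower Bound}

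The two terms of $I$ can be of the same size and of opposite signs. The next result shows that only the nilpotent part of $\Phi$ can be cancelled. Fix a conformal metric on $X$, put $r=\sup_X|\Phi|$, and let ${\cal N}\subset{\rm End}\,V$ be the cone of nilpotent matrices.

\begin{proposition}\label{lower}
There is a constant $C$ such that every Schottky connection satisfies
$$I(A)\geq\int_X\dist(\phi,{\cal N})^2\,dx\,dy-Cr .$$
\end{proposition}

\begin{proof}
Suppose that over some region of $N$ the flat bundle with fibre $V$ has a parallel full flag $\xi$. In a local unitary frame adapted to $\xi$ the connection is $A_0+n$, with $A_0$ diagonal and $n$ strictly upper triangular. Flatness gives $dA_0=0$ and $\cs(A_0+n)=0$. By (\ref{imcs}),
\begin{equation}\label{beta}
\frac{4i}3\tr P^3=-d\beta_\xi,\qquad\beta_\xi=\frac i2\tr(n\wedge n^*).
\end{equation}
The form $\beta_\xi$ does not depend on the adapted frame.

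On $X$, split $\phi=\phi_++\phi_0+\phi_-$ into its strictly upper, diagonal and strictly lower parts in this frame. Since $\Phi=2P^{1,0}$, we have $\phi_+=n_z$ and $\phi_-=n_{\bar z}^*$. Hence $\beta_\xi=(|\phi_+|^2-|\phi_-|^2)dx\,dy$, and
\begin{equation}\label{bulk}
|\phi|^2dx\,dy-\beta_\xi=(|\phi_0|^2+2|\phi_-|^2)dx\,dy\geq\dist(\phi,{\cal N})^2dx\,dy .
\end{equation}

Cut $N$ into $g$ solid tori along $g-1$ fixed disjoint discs. Each solid torus has cyclic fundamental group, and so carries a parallel full flag. Apply (\ref{beta}) and Stokes' theorem to each piece. In view of (\ref{bulk}), it remains to prove
\begin{equation}\label{disc}
\Big|\int_\Delta(\beta_\xi-\beta_{\xi'})\Big|\leq Cr
\end{equation}
for each cutting disc $\Delta$ and any two parallel flags $\xi,\xi'$ over it.

The flat bundle is trivial over $\Delta$. We can therefore pass from $\xi$ to $\xi'$ through parallel flags in at most $\binom{\dim V}2$ steps, changing one subspace at a time. So assume that $\xi$ and $\xi'$ differ only in their $j$-th subspaces. These give two distinct parallel lines in the rank two bundle $\xi_{j+1}/\xi_{j-1}$, spanned by parallel sections $v$ and $v'$. The adapted frames differ by a unitary $2\times2$ block, and the entries outside this block contribute equally to $\beta_\xi$ and $\beta_{\xi'}$.

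Put $c=\langle v',v\rangle/(|v||v'|)$ and $\ell=\log(|v'|/|v|)$, so that $|c|<1$. Gram--Schmidt orthonormalization gives the remaining entries:
$$n_1=-\frac{dc+c\,d\ell}{\sqrt{1-|c|^2}},\qquad n_1'=-\frac{d\bar c-\bar c\,d\ell}{\sqrt{1-|c|^2}} .$$
Up to the normalization of $\tr$, we find
$$\beta_\xi-\beta_{\xi'}=\frac{i\,dc\wedge d\bar c}{1-|c|^2}=d\gamma,\qquad\gamma=-\log(1-|c|^2)\,d\arg c .$$
The form $\gamma$ is smooth on $\Delta$, including where $c=0$. Both $n_1$ and $n_1'$ are entries of $2P$ in unitary frames, and $n_1+\bar n_1'=-2\,dc/\sqrt{1-|c|^2}$. So along $\partial\Delta\subset X$ we have
$$|\gamma|\leq Cr\,\frac{\sqrt{1-|c|^2}\;\big|\log(1-|c|^2)\big|}{|c|}\leq C'r .$$
Stokes' theorem now gives (\ref{disc}).
\end{proof}

\subsection{The Image of the Schottky Map}

\begin{theorem}\label{onto}
Let $g\geq2$. For every marking of $X$, every very stable $G$-bundle is isomorphic to $E_\rho$ for some $\rho\in G^g$. In particular, the image of $S$ contains a Zariski open dense subset of $\M$.
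\end{theorem}

\begin{proof}
Let $\cR^{vs}\subset\cR$ be the very stable locus, a connected complex manifold. Take a compact coordinate ball $B\subset\cR^{vs}$ and represent its points $y$ by a smooth family $a(y)$, with the standard frame at $x_0$. If $\tilde S(\rho)=y\in B$, the flat structure of $E_\rho$ gives a connection $A$ on $X$ with $(0,1)$-part $a(y)$ and holonomy $\rho$. It depends smoothly on $\rho$, and its flatness reads
\begin{equation}\label{ell}
\bar\partial_{a(y)}\Phi=-F_{a(y)-a(y)^*}.
\end{equation}

We claim that there are $c,C>0$, depending only on the family over $B$, with
\begin{equation}\label{coercive}
I(A)\geq cr^2-C .
\end{equation}
By proposition \ref{lower} it suffices to bound $r^{-2}\int\dist(\phi,{\cal N})^2$ from below for large $r$. Suppose that it tends to zero along a sequence with $r\to\infty$ and $y\to y_\infty$. By (\ref{ell}) and elliptic estimates, a subsequence of $\Phi/r$ converges uniformly to a holomorphic Higgs field of supremum norm one on the bundle $y_\infty$. This field is nilpotent at every point, contrary to very stability. So (\ref{coercive}) holds.

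Now let $\rho$ move along a path with image in $B$. Lemma \ref{cs} and (\ref{coercive}) give
$$|\dot I|\leq C(1+r)|\dot y|\leq C'(I+C')^{1/2}|\dot y| .$$
If the image path has finite length, then $I$, and hence $r$, stays bounded. By (\ref{ell}) the connections then stay in a relatively compact set for the $C^\infty$ topology, and so $\rho$ stays in a compact subset of $G^g$.

The point $\rho=1$ is regular, so the critical set of $\tilde S$ is a proper analytic subset. The critical values therefore lie in a countable union of submanifolds of real codimension at least two. Choose $\rho_0$ near $1$ such that $y_0=\tilde S(\rho_0)$ is very stable and is not a critical value. Let $y_1\in\cR^{vs}$ be arbitrary. By transversality there is a smooth path $y:[0,1]\to\cR^{vs}$ from $y_0$ to $y_1$ which avoids the critical values on $[0,1)$.

Let $[0,s_0)$ be the maximal such subinterval of $[0,1)$ on which the path lifts, starting at $\rho_0$. Apply the preceding paragraph to a ball around $y(s_0)$. The lift has an accumulation point $\rho_*$ as $s\to s_0$, and $\tilde S(\rho_*)=y(s_0)$ because the connections converge along a subsequence. If $s_0<1$, then $\rho_*$ is regular and the lift continues past $s_0$. Hence $s_0=1$ and $\tilde S(\rho_*)=y_1$.
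\end{proof}

\section{The Abelian Transform and the Jacobian of the Schottky Map}\label{s4}

In this section $g\geq2$. Theorem \ref{onto} gives no information about divisors of bundles that are not very stable. It also allows divisors over which all sheets of $S$ are ramified. We now deal with both.

\subsection{Rank One}

For $z\in\C^g$, let $\chi_z$ be the rank one local system on $N$ with holonomies $e^{2\pi iz_i}$. Let $L_z$ be the corresponding line bundle on $X$. The map $z\mapsto L_z$ identifies $\C^g/\Lambda$ with the Jacobian, where $\Lambda=\Z^g+\Omega\Z^g$. Let $j(z)$ be the determinant of the natural map of $g$-dimensional spaces
\begin{equation}\label{jmap}
\C^g=H^1(N,x_0;\chi_z)\longrightarrow H^1(X,L_z(-x_0)).
\end{equation}
The lines $\det H^1(X,L_z(-x_0))$ form a bundle on the Jacobian whose class is the principal polarization. We trivialize its pull-back to $\C^g/\Z^g$ in the classical way, so that $j$ is a $\Z^g$-periodic entire function.

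\begin{lemma}\label{jlemma}
The function $j$ has the following properties.
\begin{itemize}
\item[a)] $j(0)\neq0$, and $j(\Omega n)=0$ for every nonzero $n\in\Z^g$.
\item[b)] If $z\notin\Lambda$, then $j(z)=0$ if and only if $j(-z)=0$.
\item[c)] $j(z)=\sum_{n\in\Z^g}p_n\,e^{\pi in\cdot\Omega n+2\pi in\cdot z}$, with $|p_n|\leq Ce^{C|n|}$.
\end{itemize}
\end{lemma}

\begin{proof}
a) At $z=0$ the map (\ref{jmap}) is injective, since a holomorphic one-form with vanishing $a$-periods is zero. At $z=\Omega n\neq0$ the local system is nontrivial, so the coboundary of a nonzero vector in its fibre at $x_0$ is a nonzero element of the source. This element maps to zero, because $L_z$ has a holomorphic section not vanishing at $x_0$.

b) If $z\notin\Lambda$, the line of coboundaries maps injectively. So $j(z)=0$ exactly when the subspaces $H^1(N,\chi_z)$ and $H^0(X,K_X\otimes L_z)$ of $H^1(X,\chi_z)$ meet nontrivially. Both have dimension $g-1$, half that of the ambient space. Their annihilators under the cup product are the corresponding subspaces for $-z$.

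c) Put $y=\Imm z$. The connection $\chi_z$ differs from the flat unitary connection on $L_z$ by a holomorphic one-form of size $O(|y|)$. Under (\ref{jmap}), the $i$-th basis vector goes to the class of a parallel section of $\chi_z$ times $\bar\partial$ of a fixed cut-off function near $a_i$. This form has unitary norm at most $Ce^{C|y|}$. In the classical trivialization this means
$$|j(z)|\leq C\exp\big(\pi\,y\cdot(\Imm\Omega)^{-1}y+C|y|\big).$$
Now compute the $n$-th Fourier coefficient on the torus $y=-(\Imm\Omega)n$.
\end{proof}

Part c) says that $j$ is the abelian CST of \cite{FMN1}, at time one, of the formal series $p(\xi)=\sum p_ne^{2\pi in\cdot\xi}$. Part a) will show that $p$ is, up to a constant, a reciprocal of Riemann's theta function $\vartheta(\xi)=\sum_ne^{\pi in\cdot\Omega n+2\pi in\cdot\xi}$.

\begin{lemma}\label{coset}
If $z\notin\Lambda$ and $d\geq1$ is an integer, then $j$ does not vanish identically on $z+d\,\Omega\Z^g$.
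\end{lemma}

\begin{proof}
Formal Fourier series whose coefficients grow at most exponentially form a module over the ring of $\Z^g$-periodic entire functions. By lemma \ref{jlemma} c), in this module
$$J_z(\xi):=\sum_ne^{\pi in\cdot\Omega n+2\pi in\cdot z}\,j(z+\Omega n)\,e^{2\pi in\cdot\xi}=\vartheta(\xi+z)\,p(-\xi).$$
For $z=0$, lemma \ref{jlemma} a) gives $\vartheta(\xi)p(-\xi)=j(0)$. Therefore
$$\vartheta(\xi)J_z(\xi)=j(0)\,\vartheta(\xi+z).$$

Suppose that $j$ vanishes on $z+d\,\Omega\Z^g$. Then $\sum_\eta J_z(\xi+\eta)=0$, where $\eta$ runs over $d^{-1}\Z^g/\Z^g$. Multiplying by $\prod_\eta\vartheta(\xi+\eta)$, we obtain the identity of entire functions
$$\sum_\eta\vartheta(\xi+\eta+z)\prod_{\eta'\neq\eta}\vartheta(\xi+\eta')=0 .$$
The theta divisor $\Theta$ of the Jacobian is irreducible and is preserved by no nonzero translation. At a general point $\xi$ of $\Theta$, the identity thus reduces to $\vartheta(\xi+z)=0$. Hence $\Theta+z=\Theta$, and $z\in\Lambda$.
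\end{proof}

\subsection{Divisors in the Moduli Space}

\begin{proposition}\label{divisor}
For every irreducible divisor $D\subset\M'$ there is a point $\rho\in G^g$ with $S(\rho)\in D$ and $\Pi(\rho)\neq0$ at which $S$ is a submersion.
\end{proposition}

\begin{proof}
Let $\theta$ be a theta function with divisor $D$. It suffices to find a regular point $\rho\in T_\C^g$ with $\theta(E_\rho)=0$ and $\Pi(\rho)\neq0$. Indeed, $\tilde S$ is then a local isomorphism at $\rho$, and by (c) the set $\cR'$ is dense in the hypersurface $\{\theta=0\}\subset\cR$. A suitable nearby point has the required properties.

Write $\rho=e^{2\pi iv}$ with $v\in\h\otimes\C^g$. The bundles $E_\rho$ are parametrized by the abelian variety ${\cal A}=\La\otimes(\C^g/\Lambda)$, on which $\cL$ is ample. If $\theta$ vanishes identically on ${\cal A}$, take $\rho=1$. Otherwise $\theta$ vanishes on some irreducible divisor $D_0\subset{\cal A}$.

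Decompose (\ref{dS}) and $\Pi$ into root spaces. The point $\rho$ is regular with $\Pi(\rho)\neq0$ exactly when $\prod_{\alpha>0}f(\alpha(v))\neq0$, where
$$f(z)=j(z)\,j(-z)\prod_{i=1}^g\prod_{n\geq1}(1-q_i^ne^{2\pi iz_i})(1-q_i^ne^{-2\pi iz_i}).$$
Suppose that this product vanishes on the whole preimage $\tilde D_0\subset\h\otimes\C^g$ of $D_0$.

Each irreducible component of $\tilde D_0$ is then a component of some hypersurface $\{f\circ\alpha=0\}$. It is invariant under translation by $(\ker\alpha)\otimes\C^g$, and hence so is $D_0$. The kernels of two distinct positive roots span $\h$, so the root $\alpha$ is the same for all components. The locus $\alpha(v)\in\Lambda$ has codimension $g\geq2$. We can therefore choose $v\in\tilde D_0$ with $z=\alpha(v)\notin\Lambda$. Translating $v$ by $\check\alpha\otimes\Omega n$, we get
\begin{equation}\label{fzero}
f(z+2\Omega n)=0\qquad\mbox{for all }n\in\Z^g.
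\end{equation}

For each $i$, the set of $n$ with $(z+2\Omega n)_i\in\Z+\tau_i\Z$ is either empty or a coset of a subgroup. By (\ref{irr}) this subgroup has rank less than $g$. These $g$ sets thus lie in rational affine hyperplanes, and some coset $n_0+d\Z^g$ avoids them all. On that coset, (\ref{fzero}) and lemma \ref{jlemma} b) give $j(z+2\Omega n)=0$. This contradicts lemma \ref{coset}.
\end{proof}

\section{Non-abelian Theta Functions in Arbitrary Genus}\label{s5}

We say that a function \emph{descends to $\M$} if it takes the same value at any two points of $\{\Pi\neq0\}$ whose bundles are polystable and isomorphic.

\subsection{Functions Whose Norm Descends}

\begin{theorem}\label{descent}
Let $g\geq2$ and $s\in{\mathbb R}$. Let $F\neq0$ be a holomorphic function on $G^g$, or more generally a meromorphic function such that $\Pi F$ is holomorphic. Then $|F|^2\nu^s$ descends to $\M$ if and only if $s$ is an integer $k\geq0$ and $F=S^*\theta$ for some $\theta\in V_k$.
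\end{theorem}

We use two extension theorems for meromorphic functions on a complex manifold of dimension $n$. They extend across a closed set of $(2n-3)$-dimensional Hausdorff measure zero \cite{Sh}. They also extend across an irreducible hypersurface, provided that they extend near one of its points (Levi and Thullen, see \cite{Si}).

\begin{proof}
One direction is (\ref{norm}). For the other, choose $m>0$ and a nonzero $\theta_0\in V_m$ such that $U=\{\theta_0\neq0\}\subset\M$ consists of bundles that are very stable and regularly stable. Put $F_0=S^*\theta_0$. By (\ref{norm}) and the hypothesis, there is a function $u$ with
\begin{equation}\label{u}
\log|F|-\frac sm\log|F_0|=u\circ S\qquad\mbox{on }S^{-1}(U)\setminus\{\Pi=0\}.
\end{equation}

The function $|F|$ is constant on conjugation orbits, so $F$ is $\Ad$-invariant. Over $U$, the map $\cR\to\M$ is a principal bundle for the adjoint group, and $\tilde S$ is equivariant. Hence $Z=S^{-1}(U)/G$ is a connected manifold of dimension $n=\dim\M$, and $F$, $F_0$ and $\Pi$ are functions on it. The map $S:Z\to U$ is onto by theorem \ref{onto}, and it has rank $n$ at a general point.

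\emph{Step 1: the form $\omega=2\partial u$ is meromorphic on $U$.} Suppose that $y\in U$ has a preimage that is isolated in its fibre. Near this preimage $S$ is a finite branched covering of a neighbourhood of $y$, of degree $d$ say. Choose there a branch of $F_0^{s/m}$, and let $f$ be the product of the values of $F/F_0^{s/m}$ on the $d$ sheets. Then $f$ is meromorphic near $y$, and $u=\frac1d\log|f|$ outside a proper analytic subset. So $\omega=\frac1d\,df/f$ is meromorphic near $y$.

The remaining points of $U$ form a closed set. It lies in the image of the set of points of $Z$ that are not isolated in their fibres. The latter set is analytic of dimension at most $n-1$, and $S$ has fibres of positive dimension on it. Its image thus lies in a countable union of complex submanifolds of dimension at most $n-2$. The first extension theorem now applies to the coefficients of $\omega$.

\emph{Step 2: $\omega$ is rational.} Let $D\subset\M'$ be an irreducible divisor. By proposition \ref{divisor}, near each point of a nonempty open subset of $D$ the map $S$ has a holomorphic section $\varsigma$ with values in $\{\Pi\neq0\}$. There
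\begin{equation}\label{local}
u=\log|F\circ\varsigma|-\frac sm\log|F_0\circ\varsigma| ,
\end{equation}
where $F\circ\varsigma$ is holomorphic and $F_0\circ\varsigma$ represents $\theta_0$ in a local frame. Apply this to the components of $\M'\setminus U$. By the second extension theorem, $\omega$ is meromorphic on $\M'$. Since $\M$ is normal and projective and $\M\setminus\M'$ has codimension at least two, $\omega$ is rational.

\emph{Step 3: identification of $F$.} By (\ref{local}), the closed form $\omega$ has at most a logarithmic pole along each $D$, with residue
$$n_D-\frac sm\,{\rm ord}_D\theta_0,\qquad n_D={\rm ord}_D(F\circ\varsigma)\in\Z_{\geq0}.$$
Only finitely many $n_D$ are nonzero. By (c), $\sum n_DD$ is the divisor of some $\theta\in V_k$ with $k\geq0$. Put
$$w=u-\frac1m\log\big|\theta^m/\theta_0^k\big| .$$
In any local algebraic frame of $\cL$, the form $2\partial w-\frac{k-s}m\,d\log\theta_0$ is rational and has no polar divisor. Hence, locally on $\M'$,
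$$w=\frac{k-s}m\log|\theta_0|+\mbox{a pluriharmonic function}.$$
So one of $\pm w$ is plurisubharmonic on $\M'$. Any two points of $\M'$ lie on a connected complete curve in $\M'$, and therefore $w$ is constant. As $\theta_0$ has zeros in $\M'$, this forces $s=k$. By (\ref{u}), $F/S^*\theta$ then has constant modulus, so it is constant.
\end{proof}

\subsection{CST and Non-abelian Theta Functions}

We can now pose Problem 1 of \cite{FMN2} in any genus. We do not assume that the distributions are $\Ad$-invariant.

\begin{problem}\label{prob}
Determine the times $t>0$ and the distributions $\psi$ on $K^g$ for which
$$|C^\tau_t\psi|^2\,|\Pi|^{-2}\,\nu^{\frac1t-h}$$
descends to $\M$.
\end{problem}

Fix a measure $\mu$ on $\M$ with an integrable density that is positive almost everywhere, for instance the symplectic volume. A \emph{fundamental domain} is a Borel set ${\cal D}$ of conjugacy classes in $G^g$ which $S$ maps bijectively onto a set of full measure. We give it the pulled back measure and put
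\begin{equation}\label{ip}
\langle\langle\Psi,\Psi'\rangle\rangle=\int_{\cal D}\overline\Psi\,\Psi'\,|\Pi|^{-2}\,\nu^{\frac1t-h}\,S^*d\mu .
\end{equation}

\begin{theorem}\label{main}
Let $K$ be compact, simple and simply connected, and let $X$ have genus $g\geq1$ and any marking. If $g=1$, assume that $K$ is not one of the groups $Sp(n)$, $n\geq1$.
\begin{itemize}
\item[1.] Problem \ref{prob} has a nonzero solution if and only if $t=1/(k+h)$ for an integer $k\geq0$.
\item[2.] For such $t$ the solutions form a vector space $\cF_k$ of $\Ad$-invariant distributions, and
$$C^\tau_{1/(k+h)}(\cF_k)=\Pi\cdot S^*V_k .$$
In particular $\dim\cF_k$ is the Verlinde number of genus $g$ and level $k$.
\item[3.] Fundamental domains exist. On $C^\tau_{1/(k+h)}(\cF_k)$ the integral (\ref{ip}) converges and does not depend on ${\cal D}$. The map $\Pi\,S^*\theta\mapsto\theta$ is a unitary isomorphism onto $V_k$ with its $L^2(\M,\mu)$ product.
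\end{itemize}
\end{theorem}

\begin{proof}
Let $\psi\neq0$ be a solution and put $F=C^\tau_t\psi/\Pi$. For $g\geq2$, theorem \ref{descent} shows that $1/t-h$ is an integer $k\geq0$ and that $F\in S^*V_k$. For $g=1$ this is lemma \ref{genus1} below.

Conversely, let $\theta\in V_k$. We check (\ref{gauss}) for $F=S^*\theta$. By continuity we may assume that $E_\rho$ is polystable. Thicken the discs bounded by the $a_i$ to slabs which meet $X$ in the chosen annuli. The rest of $N$ is a ball, over which we give the flat bundle a parallel metric. Across the $i$-th slab the holonomy changes this metric by $\rho_i^*\rho_i=e^{4\pi Y_i}$. We interpolate along the corresponding geodesic of $G/K$, using a function $f_i$ that goes from $0$ to $1$.

In a unitary gauge, $P$ vanishes on the ball and is conjugate to $\pm2\pi Y_i\,df_i$ on the slabs. Hence $\tr P^3=0$ and
$$I(A)=4\pi^2\sum_i|Y_i|^2\int_X|df_i|^2 .$$
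The infimum of the $i$-th Dirichlet integral is $1/m_i$. So (\ref{upper}) gives (\ref{gauss}). By lemma \ref{growth}, $\Pi\,S^*\theta=C^\tau_{1/(k+h)}\psi$ for a unique distribution $\psi$. It is $\Ad$-invariant by uniqueness, and it solves problem \ref{prob} by (\ref{norm}). This proves 1 and 2.

For 3, the image of $S$ has full measure. For $g\geq2$ this is theorem \ref{onto}, and for $g=1$ already $S(T_\C)=\M$. By Sard's theorem, almost all of $\M$ is covered by the domains of countably many local sections of $S$. Making these domains disjoint gives a fundamental domain. By (\ref{norm}), the integral (\ref{ip}) equals the $L^2$ product of the corresponding theta functions. This is finite because $|\theta|^2$ is bounded.
\end{proof}

\subsection{The Case of Genus One}

Let $g=1$, let $W$ be the Weyl group, and let $\sigma$ be the Weyl denominator. We use the results of \cite{Lo,KP}. The function $\sigma\Pi$ is, up to a constant, the $W$-anti-invariant theta function of level $h$ on $\h$. Every anti-invariant theta function is $\sigma\Pi$ times an invariant one. The invariant theta functions of level $k$ are the restrictions to $T_\C$ of the elements of $S^*V_k$.

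In particular $|\sigma\Pi|^2\nu^h$ descends to $\M$. For an invariant distribution, problem \ref{prob} therefore asks that $|\sigma\,C^\tau_t\psi|^2\nu^{1/t}$ be periodic under $\tau\La$. For $SU(n)$ this is exactly Problem 1 of \cite{FMN2}, and the argument given there adapts as follows.

\begin{lemma}\label{genus1}
Let $g=1$ and $K\neq Sp(n)$. If $\psi\neq0$ solves problem \ref{prob}, then $k=1/t-h$ is a non-negative integer and $C^\tau_t\psi\in\Pi\cdot S^*V_k$.
\end{lemma}

\begin{proof}
The modulus of $C^\tau_t\psi$ is constant on general conjugacy classes, so this function is $\Ad$-invariant. Put $f=\sigma\,C^\tau_t\psi$, a function on $\h$. By (\ref{nu1}) and periodicity,
$$f(v+\tau\beta)=c(\beta)\,e^{-\pi i(2\langle\beta,v\rangle+\tau|\beta|^2)/t}f(v),\qquad\beta\in\La,$$
for a unitary character $c$ of $\La$. Since $f$ is $\La$-periodic, $\langle\La,\La\rangle\subset t\Z$. As $K\neq Sp(n)$, two coroots have product $-1$, so $1/t$ is an integer.

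Anti-invariance of $f$ makes $c$ invariant under $W$, so that $c(\check\alpha)^{\alpha(\beta)}=1$ for all roots $\alpha$ and all $\beta\in\La$. Again because $K\neq Sp(n)$, we have $\alpha(\La)=\Z$ for every root. Hence $c=1$, and $f$ is an anti-invariant theta function of level $1/t$.
\end{proof}

\begin{remark}
For $g=1$, take $d\mu$ to be a suitable constant times $|\sigma\Pi|^2\nu^h$ times Lebesgue measure. Then (\ref{ip}) is the modified Hall product of \cite{FMN2}. The exclusion of $Sp(n)$ cannot simply be dropped in genus one, in view of the extra solutions found there for $SU(2)=Sp(1)$.
\end{remark}

\section{General Comments and Conclusions}

In every genus, the requirement that a norm density descend to the moduli space quantizes the level and singles out the non-abelian theta functions. For $g\geq2$ the intrinsic form of this statement is theorem \ref{descent} for holomorphic $F$, which involves only the marked curve. The annuli and the factor $\Pi$ are needed only to pass to Hall's transform. In lemma \ref{growth}, $\Pi$ adds $h$ to the Gaussian growth and cancels the exponential growth of the Jacobian in (\ref{hall}).

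Two questions are left open. First, theorem \ref{onto} does not decide whether every stable bundle is a Schottky bundle, because the estimate (\ref{coercive}) uses the absence of nilpotent Higgs fields. Proposition \ref{divisor} shows only that the image of $S$ contains a nonempty open piece of every divisor.

Second, in genus one the space $\cF_k$ and its inner product do not depend on the curve \cite{FMN2}. For $g\geq2$ our space $\cF_k$ is constructed from $X$ and $\tau$, and we prove no such independence. In particular, we do not claim that the product (\ref{ip}) is parallel for the Hitchin connection.

\end{document}
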